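\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Minimal flows and contact structures]
{Minimal flows in dimension three: transverse contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C10, 57K33; Secondary: 37B05, 32Q65, 57R30.}
\keywords{Minimal flow, tight contact structure, transverse foliation,
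Levi-flat graph.}

\begin{abstract}
A flow is minimal if all of its orbits are dense. Few topological
restrictions on such flows are known in dimension three, and those that come
from symplectic topology require a smooth invariant volume. We prove that
every smooth minimal flow on a closed oriented three-manifold is transverse
to a contact structure, and that every contact structure transverse to it is
universally tight. No invariant volume is assumed. It follows that on a given
manifold only finitely many homotopy classes of vector fields contain a
minimal one, and that the Euler class of a minimal flow is bounded by the
Thurston norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about flows on three-manifolds is how much of their
recurrence is dictated by topology. For periodic orbits the answer is very
little, since by the work of Kuperberg~\cite{Ku} every closed three-manifold
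carries a smooth flow with neither stationary points nor periodic orbits.
Minimal flows, in which every orbit is dense, are much less understood. The
classical examples are linear flows on the torus, nilflows, and horocycle
flows, and the search for topological obstructions goes back to Gottschalk.
Its history is described in~\cite{FH}. As far as we know, it has remained
open whether every nonsingular vector field on a closed oriented
three-manifold is homotopic to a minimal one.

One way to bring in topology is to find a foliation or a contact structure
transverse to the flow. Goodman~\cite{Go} asked when a transverse foliation
exists, and she answered the question for flows whose chain recurrent set is
hyperbolic and one-dimensional. Transverse foliations can be perturbed to
transverse contact structures~\cite{ET,Bo,KR}, and suitable pairs of
transverse contact structures give back foliations, see~\cite{MZ}. These
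results require either hyperbolicity or a transverse structure to start from.
The idea of deriving a transverse foliation from minimality appears in the
preprint~\cite{Vi}, whose main claim is treated as open in~\cite{FH} and is
not used here.

A second approach comes from gauge theory and symplectic topology.
Taubes~\cite{Ta} showed that an exact volume-preserving flow of nonzero
helicity is not uniquely ergodic. Fish and Hofer~\cite{FH} proved that compact
regular energy levels in~$\RR^4$ are not minimal, and neither are Hamiltonian
flows which are joined by an exact symplectic cobordism to certain contact
manifolds, overtwisted ones among them. See~\cite{CGP} for further
developments. In all of this work the flow preserves a smooth volume and
satisfies an additional global hypothesis.

We show that minimality alone suffices. Every smooth minimal flow on a closed
oriented three-manifold is transverse to a contact structure, and any such
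contact structure is universally tight. The rigidity theorems of contact
topology therefore apply to minimal flows. In particular, all but finitely
many homotopy classes of vector fields contain no minimal one.

For existence, we use graphs in $\RR\times M$, equipped with an almost complex
structure adapted to the flow. A strictly pseudoconvex or pseudoconcave graph
defines a transverse contact structure. If there is no such graph, then
Perron's method gives two families of holomorphic curves which cannot cross
each other, and minimality turns them into a transverse foliation. The local
theory is modeled on the work of Shcherbina~\cite{Sh} and of S\l{}odkowski and
Tomassini~\cite{ST} on Levi-flat graphs in~$\CC^2$. For tightness, we follow
the scheme of Fish and Hofer, in which a nearly vertical piece of one
holomorphic disc is forced to meet the lowest part of another. The additional
ingredient is a chart, built from an invariant measure, in which the estimates
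are uniform along volume-preserving approximations of the flow.

Section~\ref{sec:results} states the results and derives their consequences,
and Section~\ref{sec:prelim} collects background material. The transverse
contact structure is constructed in Section~\ref{sec:existence}. Its tightness
is proved in Section~\ref{sec:tight}.

\section{The main results and their consequences}
\label{sec:results}

Throughout, $M$ is a closed, connected, oriented three-manifold, and vector
fields are of class~$C^\infty$. A contact structure may be positive or
negative with respect to the orientation of~$M$. It is \emph{universally
tight} if its lift to the universal cover contains no overtwisted disc. The
following statement combines Theorems~\ref{thm:existence} and~\ref{thm:tight}.

\begin{thm}[Contact structures transverse to minimal flows]
\label{thm:main}
Let $X$ be a vector field on~$M$ whose flow is minimal. Then:
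\begin{itemize}
\item[(a)] There is a contact structure transverse to~$X$.
\item[(b)] Every contact structure transverse to~$X$ is universally tight.
\end{itemize}
\end{thm}

Every~$M$ has infinitely many homotopy classes of nonsingular vector fields.
Thus the next result excludes minimal flows from infinitely many classes on
every~$M$, including those manifolds which do carry minimal flows.

\begin{cor}[Finiteness of homotopy classes]
Only finitely many homotopy classes of nonsingular vector fields on~$M$
contain a vector field whose flow is minimal.
\end{cor}

\begin{proof}
The homotopy class of a cooriented plane field determines that of any
positively transverse vector field. By the theorem of Colin, Giroux, and
Honda~\cite{CGH}, applied to both orientations of~$M$, only finitely many
homotopy classes of plane fields contain a tight contact structure.
\end{proof}

\begin{cor}[Bound for the Euler class]
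Suppose that the flow of~$X$ is minimal, and let~$e$ be the Euler class of the
normal bundle $TM/\RR X$. Then every closed, connected, oriented surface~$F$
embedded in~$M$ satisfies
\[
  |\langle e,[F]\rangle|\le\max\{0,-\chi(F)\}.
\]
\end{cor}

\begin{proof}
The normal bundle is isomorphic to any transverse plane field, and tight
contact structures satisfy this inequality by a theorem of
Eliashberg~\cite{El92}.
\end{proof}

We do not claim that the sign of the contact structure can be prescribed, or
that a transverse foliation always exists. Nor does Theorem~\ref{thm:main}
determine which manifolds carry minimal flows.

\section{Preliminaries}
\label{sec:prelim}

This section fixes notation, proves an area estimate, and lists the facts
about holomorphic curves that we quote.

\subsection{Minimal flows}

We write~$\Phi_t$ for the flow of~$X$. A \emph{flow box} is a positively
oriented chart $(w,z)$, with $w=(w_1,w_2)$, in which $X=\partial_z$. It is
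always taken to be relatively compact in a larger one. A minimal flow has no
stationary or periodic orbits, so every compact orbit segment lies in a flow
box. Every half-orbit is dense, since its limit set is closed and invariant.
By compactness, for every open disc~$\Sigma$ transverse to~$X$ there is
a~$T>0$ such that all orbit segments of duration~$T$ meet~$\Sigma$.

\subsection{Adapted almost complex structures}

Let $X$ be any nonsingular vector field. Choose a one-form~$\alpha$ with
$\alpha(X)=1$ and a complex structure~$j$ on $TM/\RR X$ which induces its
orientation. Let~$s$ be the first coordinate on $\RR\times M$, and let~$\pi$
be the projection to~$M$. The \emph{adapted} almost complex structure is
given by $J\partial_s=X$ and by $J=j$ on $\ker\alpha\cong TM/\RR X$. It is
invariant under translations in~$s$, and $C+t$ denotes the translate of a
set~$C$. The maps $s+it\mapsto(s,\Phi_t(p))$ are holomorphic, and we call
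their images \emph{vertical planes}. In Section~\ref{sec:tight} we also allow
$\alpha=\alpha_s$ to vary with~$s$ on a compact interval.

A \emph{curve} is a $J$-holomorphic map~$u$ from a Riemann surface without
constant components, or its image. Gradients and Laplacians refer to conformal
coordinates $(t_1,t_2)$, and two-forms on the domain are identified with their
densities. Let $\nabla^\perp u$ be the image of~$du$ in $TM/\RR X$. The
Cauchy--Riemann equation gives
\begin{equation}\label{eq:cr}
  u^*\alpha=-\partial_2s\,dt_1+\partial_1s\,dt_2,\qquad
  u^*(ds\wedge\alpha)=|\nabla s|^2 .
\end{equation}
Hence $|\nabla u|$ is comparable to $|\nabla s|+|\nabla^\perp u|$. Every
two-form on~$M$ pulls back to $O(|\nabla^\perp u||\nabla u|)$.

In a flow box we have $\alpha=dz+a(w,z)\cdot dw$ and
$\partial_2w=j(w,z)\partial_1w$. Thus the differential of~$w$ along a curve
is either zero or orientation preserving with bounded distortion. Both
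$u^*(dw_1\wedge dw_2)$ and $|\nabla^\perp u|^2$ are comparable to
$|\nabla w|^2$, and $|\nabla u|$ is comparable to $|\nabla z|+|\nabla w|$.
Where~$\alpha$ is independent of~$s$, differentiating these equations yields
\begin{equation}\label{eq:laplace}
  \Delta s=u^*d\alpha,\qquad
  |\Delta w|+|\Delta z|\le C|\nabla w|\,(|\nabla z|+|\nabla w|).
\end{equation}
The next lemma is an elementary local variant of the area bounds in~\cite{FH}.

\begin{lem}[Area on one side of a level]
\label{lem:area}
Let $K\subset U\subset M$, with~$K$ compact and~$U$ open, and let $N>0$.
Suppose that a compact curve~$u$ lies in $\{s\ge a\}$ or in $\{s\le a\}$, and
that its boundary misses $W=\{|s-a|<N+1\}\times U$. Then its area in
$\{|s-a|\le N\}\times K$ is at most
\[
  C\int_{u^{-1}(W)}|\nabla^\perp u|^2 ,
\]
where~$C$ depends only on $K$, $U$, $N$, and bounds for the structure on~$W$.
\end{lem}

\begin{proof}
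Choose a cutoff function~$\eta$ supported in~$U$ and equal to one on~$K$, and
put $g(s)=\max\{0,N+1-|s-a|\}^2$. On the relevant side of~$a$, the
derivative~$g'$ has one sign and $g^2\le C|g'|$. Apply Stokes' theorem to
$\eta^2g\alpha$. Using~\eqref{eq:cr} and $\partial_s\alpha_s(X)=0$, we get
\[
  \int\eta^2|g'||\nabla s|^2\le
  C\int\eta g\,|\nabla^\perp u|\,(|\nabla s|+|\nabla^\perp u|).
\]
The term containing $|\nabla s|$ can be absorbed on the left. Since
$|g'|\ge2$ for $|s-a|\le N$, the estimate follows.
\end{proof}

\subsection{Facts about holomorphic curves}

We use the following three results. The first two can be found in~\cite{MS},
and the third is Fish's theorem \cite[Theorem~A]{Fi}, applied to an exhaustion.

\begin{itemize}
\item[(H1)] \emph{Monotonicity.} A curve which passes through the center of a
small ball of radius~$r$ and is proper in that ball has area at least $cr^2$
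there.
\item[(H2)] \emph{Positivity of intersections.} Two branches of curves through
a point either coincide near it or have an isolated intersection of positive
index. The index is one only if both are immersed and they are transverse. An
isolated intersection persists under uniformly small perturbations.
\item[(H3)] \emph{Compactness.} Consider genus zero curves which are proper in
a fixed open set and have locally uniformly bounded area. A subsequence
converges locally in the sense of Gromov to a proper nodal curve. In
particular, the convergence is uniform, and it is smooth away from the nodes.
\end{itemize}

The Levi form of a function~$r$ at a vector~$v$ is $-d(dr\circ J)(v,Jv)$. It
equals $\Delta(r\circ u)(0)$ for every holomorphic disc~$u$ with
$\partial_1u(0)=v$. The boundary of $\{r\le0\}$ is \emph{strictly
pseudoconvex} if this form is positive on its complex tangencies, which then
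form a contact structure. The complex points of a surface in such a boundary
are the singular points of its characteristic foliation, and the nondegenerate
ones of index one are the \emph{elliptic} points, see~\cite{El90}. The next
theorem goes back to Bedford and Gaveau, Gromov, and Ye~\cite{BG,Gr,Ye}. A
complete proof is given in~\cite[Theorem~1.1]{GS}.

\begin{thm}[Filling of spheres]
\label{thm:filling}
Consider a compact almost complex four-manifold with strictly pseudoconvex
boundary which is tamed by a symplectic form and contains no nonconstant
holomorphic sphere. Let~$S$ be an embedded two-sphere in its boundary with
exactly two complex points, both elliptic. Then~$S$ bounds a compact Levi-flat
hypersurface, smooth up to the boundary except at these two points. Away from
them it is foliated by a one-parameter family of embedded holomorphic discs.
Their interiors lie in the interior of the manifold, and they meet its
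boundary transversally along curves in~$S$.
\end{thm}

\section{Transverse contact structures via Levi-flat graphs}
\label{sec:existence}

In this section the flow of~$X$ is minimal, and~$J$ is a fixed translation
invariant adapted structure. We first relate graphs in $\RR\times M$ to plane
fields and solve a local Dirichlet problem. We then show that the absence of
strictly pseudoconvex and pseudoconcave graphs leads to a pair of barriers,
and that such a pair leads to a transverse foliation.

\subsection{Graphs and plane fields}

Let~$\phi$ be a smooth function on an open subset of~$M$. The complex
tangencies of its graph $\{s=\phi\}$ project to a plane field~$\xi_\phi$,
which is the kernel of the form induced by $-d(s-\phi)\circ J$. On the lift
$X+(X\phi)\partial_s$ of~$X$, this form has the value $1+(X\phi)^2$. Hence
\emph{$\xi_\phi$ is always transverse to~$X$}.

We call~$\phi$ \emph{$J$-positive}, \emph{$J$-negative}, or \emph{flat} if the
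Levi form of $s-\phi$ on these complex tangencies is everywhere positive,
negative, or zero. In the first two cases~$\xi_\phi$ is a contact structure.
In a flow box this Levi form is given by
\begin{equation}\label{eq:levi}
  \mathcal L(\phi)=-\Hess\phi(Y_1,Y_1)-\Hess\phi(Y_2,Y_2)+b,
\end{equation}
where the frame $Y_1,Y_2$ of~$\xi_\phi$ and the term~$b$ depend smoothly on
the point and on~$d\phi$ only.

\begin{lem}[Perturbation of flat functions]
\label{lem:perturb}
Let~$\phi$ be flat on an open subset~$V$ of a flow box. On every relatively
compact open subset of~$V$ it is a uniform limit of $J$-positive functions,
and also of $J$-negative ones.
\end{lem}

\begin{proof}
The linearization of~\eqref{eq:levi} at~$\phi$ sends $e^{Nw_1}$ to
\[
  \bigl(-N^2(dw_1(Y_1)^2+dw_1(Y_2)^2)+O(N)\bigr)e^{Nw_1}.
\]
Since~$\xi_\phi$ is transverse to~$X$, this is negative on the given subset
for large~$N$. Now take $\phi\mp te^{Nw_1}$ with small $t>0$.
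\end{proof}

\subsection{The Dirichlet problem in a spindle}

We will need pseudoconvex domains around arbitrarily long orbit segments.

\begin{lem}[Spindles]
\label{lem:spindle}
Let $\{0\}\times[-T,T]$ be an orbit segment in a flow box, and put
\[
  \rho=N|w|^2+\cosh(\kappa z),\qquad G=\{\rho\le\cosh(\kappa T)\}.
\]
If first~$\kappa$ and then~$N$ are chosen large enough, then $\RR\times G$ has
strictly pseudoconvex boundary.
\end{lem}

\begin{proof}
Consider an immersed holomorphic disc at a point where it is tangent to the
boundary. There $\nabla\rho=0$, and since~$w$ has bounded distortion we obtain
$N|w||\nabla w|\le C\kappa\cosh(\kappa z)|\nabla z|$. Together
with~\eqref{eq:laplace} this gives
\[
  \Delta\rho\ge 2N|\nabla w|^2+\kappa^2\cosh(\kappa z)|\nabla z|^2
  -C'\kappa\cosh(\kappa z)\,(|\nabla z|^2+|\nabla w|^2),
\]
where~$C'$ depends only on the flow box. This is positive if $\kappa>C'$ and
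$2N>C'\kappa\cosh(\kappa T)$.
\end{proof}

Such a ball~$G$ is called a \emph{spindle}. A smooth function on~$\partial G$
is \emph{good} if its graph has exactly two complex points and both are
elliptic. The following is a version of Giroux's elimination lemma~\cite{Gi}
within the class of graphs.

\begin{lem}[Density of good boundary data]
\label{lem:good}
Good functions are uniformly dense in $C(\partial G)$.
\end{lem}

\begin{proof}
Let~$\phi$ be smooth. The contact form $\beta=-d\rho\circ J$ on
$\RR\times\partial G$ is translation invariant, and
$\beta(\partial_s)=-X\rho$ vanishes exactly over the equator $\{z=0\}$. There
the contact plane is spanned by~$\partial_s$ and~$X$. So no graph has a complex
point over the equator, and~$\beta$ is nonzero on the tangent of the equator.

Over an open hemisphere we have $\beta/\beta(\partial_s)=ds+\beta_0$, where
$d\beta_0$ is an area form. The complex points are the zeros of
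$\theta=d\phi+\beta_0$. On the unit tangent of a circle of latitude, $|\theta|$
tends uniformly to infinity as the circle approaches the equator. Fix a closed
disc~$B$ bounded by such a circle, so close to the equator that~$\theta$ has
no zeros outside~$B$ and does not vanish on $T\partial B$. By Stokes' theorem,
the vector field~$Z$ defined by $i_Zd\theta=\theta$ points out of~$B$. Its
flow~$\Psi_t$ satisfies $\Psi_t^*\theta=e^t\theta$.

This flow identifies~$\theta$ near~$\partial B$ with the radial form
$\frac12(x\,dy-y\,dx)$ near the boundary of a round disc of the same area. By
Moser's theorem, the identification extends to an area preserving
diffeomorphism of the discs. The radial form pulls back to $\theta+df$,
where~$f$ vanishes near~$\partial B$. This form has a single zero, which is
nondegenerate of index one.

Put $f_t=e^{-t}f\circ\Psi_t$ on $\Psi_{-t}(B)$, and extend it by zero. The set
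$\Psi_{-t}(B)$ contains all zeros of~$\theta$, and on it
$\theta+df_t=e^{-t}\Psi_t^*(\theta+df)$. Thus the graph of $\phi+f_t$ has
exactly one complex point over the hemisphere, and this point is elliptic.
Since $f_t\to0$ uniformly as $t\to\infty$, it remains only to treat the other
hemisphere in the same way.
\end{proof}

\begin{prop}[Flat extensions]
\label{prop:dirichlet}
Every good~$\phi$ has a continuous extension~$h_\phi$ to~$G$ which is smooth
and flat in $\inte G$. Its graph over $\inte G$ is foliated by the interiors
of compact holomorphic discs with boundary over~$\partial G$, and~$w$ is
injective on each of these interiors.
\end{prop}

\begin{proof}
For large~$C$, the form $ds\wedge dz+C\,dw_1\wedge dw_2$ tames~$J$ on
$(\RR/\ZZ)\times G$. This manifold has $\pi_2=0$, so it contains no
nonconstant holomorphic sphere. Let~$H$ be the filling of the graph~$S$
of~$\phi$ given by Theorem~\ref{thm:filling}.

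We claim that~$\partial_s$ is transverse to~$H$ along each disc~$u$. On the
boundary of~$u$ this holds because~$H$ meets the ambient boundary
transversally in the graph~$S$. Let~$\sigma$ be the normal component
of~$\partial_s$ along~$u$, and let~$\nu$ be the nowhere vanishing normal
variation given by the foliation of~$H$. Both solve the linearized
Cauchy--Riemann equation in the normal bundle, and hence so does $\sigma-c\nu$
for each real~$c$. This section has no boundary zeros. Its winding number
relative to~$\nu$ is therefore independent of~$c$, and it vanishes for
large~$c$. By the similarity principle all zeros have positive index, so there
are none. This proves the claim.

The projection from the interior of~$H$ to $\inte G$ is thus a proper local
diffeomorphism of a connected manifold onto a ball, and hence a
diffeomorphism. Being compact, $H$ is the graph of a continuous map
$G\to\RR/\ZZ$. Let~$h_\phi$ be its lift which extends~$\phi$.

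On the interior of a disc, $w$ is an orientation preserving local
diffeomorphism, because $\xi_{h_\phi}$ is transverse to~$X$. The boundary of
the disc projects to a simple closed curve in~$\partial G$. Since~$w$ maps the
two hemispheres injectively and with opposite orientations, the $w$-image of
this curve has winding numbers in $\{-1,0,1\}$. Hence almost every value
of~$w$ is taken at most once, and by openness so is every value.
\end{proof}

\subsection{Barriers and their replacements}

We use barriers in the viscosity sense.

\begin{defn}[Subsolutions and supersolutions]
An upper semicontinuous function~$\psi$ with values in $[-\infty,\infty)$ is a
\emph{subsolution} if there is no locally defined $J$-positive~$\phi$ for
which $\psi-\phi$ has a finite local maximum. A lower semicontinuous
function~$\chi$ with values in $(-\infty,\infty]$ is a \emph{supersolution} if
there is no locally defined $J$-negative~$\phi$ for which $\chi-\phi$ has a
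finite local minimum.
\end{defn}

It suffices to test strict extrema, since one can add a fourth order term
to~$\phi$. Consequently, decreasing limits of subsolutions are subsolutions.
By~\eqref{eq:levi}, flat functions are subsolutions. Replacing $(s,J)$ by
$(-s,-J)$ and reversing the orientation of~$M$ exchanges the two notions, so
every statement about subsolutions has a counterpart for supersolutions.

\begin{prop}[Existence of barriers]
\label{prop:barrier}
If there is no $J$-positive function on all of~$M$, then there is a
subsolution $\psi\not\equiv-\infty$ on~$M$.
\end{prop}

\begin{proof}
Let~$\cS$ consist of all functions $\theta=\min\{0,\phi_1,\ldots,\phi_m\}$,
$m\ge0$, of the following kind. Each~$\phi_i$ is the restriction of a
$J$-positive function to a closed ball~$B_i$, extended by~$+\infty$, and
$\theta<\phi_i$ on~$\partial B_i$. These functions are continuous, and~$\cS$
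is closed under finite minima. Put $\psi=\inf\cS$. If a continuous function
exceeds~$\psi$ on a compact set, then it exceeds some member of~$\cS$ there.

Suppose that~$\phi$ is $J$-positive and that $\psi-\phi$ has a strict local
maximum at~$p$, with value zero. Choose a small ball~$B$ around~$p$, an
$\epsilon>0$, and a $\theta\in\cS$ such that $\theta<\phi-\epsilon$
on~$\partial B$. Adjoining $(\phi-\epsilon)|_B$ to~$\theta$ gives a member
of~$\cS$ which is smaller than~$\psi$ at~$p$. This is impossible, so~$\psi$ is
a subsolution.

Now assume that $\psi\equiv-\infty$. Then some $\theta\in\cS$ is negative
everywhere, so that $\theta=\min_i\phi_i$. For small $\epsilon>0$ the set
$\{\phi_i\le\theta+\epsilon\}$ is compact in $\inte B_i$. Let~$\eta_i$ be a
cutoff function supported in $\inte B_i$ and equal to one near this set, and
put
\[
  F=\sum_i\eta_i\,e^{N(s-\phi_i)}.
\]
For large~$N$, the Levi form of $e^{N(s-\phi_i)}$ at any vector~$v$ over~$B_i$
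is at least $cNe^{N(s-\phi_i)}|v|^2$. Derivatives of~$\eta_i$ occur only where
$\phi_i>\theta+\epsilon$. So the Levi form of~$F$ is at least
$Ne^{N(s-\theta)}(c-Ce^{-N\epsilon})|v|^2$, which is positive for large~$N$.
Then $\{F=1\}$ is the graph of a $J$-positive function on~$M$, contrary to the
hypothesis.
\end{proof}

Given a spindle~$G$ and a subsolution~$\psi$ on~$M$, define the
\emph{replacement} $T_G\psi$ to be~$\psi$ outside~$G$, and
\[
  T_G\psi=\inf\{h_\phi\mid \phi\text{ is good and }\phi>\psi
  \text{ on }\partial G\}\quad\text{on }G.
\]
For a supersolution~$\chi$, we take instead the supremum over good
$\phi<\chi$.

\begin{lem}[Properties of replacements]
\label{lem:replace}
Let~$\psi$ be a subsolution and~$\chi$ a supersolution on~$M$.
\begin{itemize}
\item[(a)] $T_G\psi$ is a subsolution with $T_G\psi\ge\psi$, and $T_G\chi$ is
a supersolution with $T_G\chi\le\chi$.
\item[(b)] If $\psi\le\chi+c$ for some $c\in\RR$, then $T_G\psi\le T_G\chi+c$.
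\item[(c)] Let $p\in\inte G$ and $T_G\psi(p)>-\infty$. Then
$(T_G\psi(p),p)$ lies on a connected embedded curve
$C\subset\{s\le T_G\psi\}$ which is a closed subset of $\RR\times\inte G$, and
on which~$w$ is an injective local diffeomorphism. The same holds for
$T_G\chi$, with $C\subset\{s\ge T_G\chi\}$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that~$\psi'$ is upper semicontinuous on~$G$, is a subsolution in the
interior, and satisfies $\psi'\le\phi$ on~$\partial G$. Then
$\psi'\le h_\phi$. Indeed, a positive maximum of $\psi'-h_\phi$ would persist
as an interior local maximum when~$h_\phi$ is approximated by $J$-positive
functions as in Lemma~\ref{lem:perturb}. In particular, $h_\phi$ is monotone
in~$\phi$ and $h_{\phi+c}=h_\phi+c$, and we have $T_G\psi\ge\psi$.

By Lemma~\ref{lem:good} there are good functions~$\phi_k$ which decrease
strictly to $\psi|_{\partial G}$. The extensions $h_k=h_{\phi_k}$ then decrease
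to $T_G\psi$ on~$G$. Hence $T_G\psi$ is upper semicontinuous, equals~$\psi$
on~$\partial G$, and is a subsolution in $\inte G$. At any other point, a
local maximum of $T_G\psi-\phi$ is also one of $\psi-\phi$. This proves~(a).
For~(b), insert a good function between~$\psi$ and $\chi+c+\epsilon$
on~$\partial G$, and let $\epsilon\to0$.

For~(c), let~$u_k$ be the disc in the graph of~$h_k$ through $(h_k(p),p)$.
These discs lie below the level $\max h_1$, and $\int|\nabla^\perp u_k|^2$ is
bounded because~$w$ is injective on them. By Lemma~\ref{lem:area} and~(H3), a
subsequence converges to a proper curve in $\RR\times\inte G$ which contains
$(T_G\psi(p),p)$ and lies in $\{s\le T_G\psi\}$. No branch of the limit lies in
a vertical plane, for by unique continuation and properness~$s$ would then be
unbounded above. Each~$u_k$ has total intersection index at most one with each
vertical strip $\{w=\mathrm{const}\}$, so the limit does too. By~(H2), it is
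embedded and~$w$ is an injective local diffeomorphism on it. Let~$C$ be its
component through the given point.
\end{proof}

\subsection{From barriers to a transverse structure}

So far minimality has only been used to provide long flow boxes. Its full
strength enters now.

\begin{prop}[Transverse foliations from a pair of barriers]
\label{prop:foliation}
Suppose that~$M$ carries a subsolution $\psi\not\equiv-\infty$ and a
supersolution $\chi\not\equiv+\infty$. Then~$X$ is transverse to a foliation
with smooth leaves and continuous tangent plane field.
\end{prop}

\begin{proof}
\emph{Step 1: Two families of curves.}
We repeatedly replace $(\psi,\chi)$ by $(T_G\psi,T_G\chi)$ for various
spindles~$G$. By Lemma~\ref{lem:replace}(a),(b), this does not change
$c=\max(\psi-\chi)\in[-\infty,\infty)$. If $c=-\infty$, put
\[
  P^-=\{\psi>-\infty\},\qquad P^+=\{\chi<\infty\}.
\]
These sets are disjoint. Otherwise add a constant to~$\chi$ so that $c=0$, and
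put $P^-=P^+=\{\psi=\chi\}$. In both cases the sets~$P^\pm$ are nonempty and
grow under replacement. If $c=0$, the common value of~$\psi$ and~$\chi$ at a
point of~$P^\pm$ never changes afterwards.

If $p\in P^\pm\cap\inte G$, then Lemma~\ref{lem:replace}(c) gives a
curve~$C^\pm$ through a point over~$p$. Its projection lies in the new
set~$P^\pm$. This is immediate if $c=-\infty$. If $c=0$, then~$C^-$ and~$C^+$
meet, while~$C^-$ misses $C^++t$ for all $t>0$. By~(H2) they have no isolated
intersection. Hence they coincide and lie in the common part of the two
graphs. In both cases, any two curves obtained in this way, at any stages,
satisfy
\begin{equation}\label{eq:nocross}
  C^-\cap(C^++t)=\varnothing\qquad\text{for all }t\ne0.
\end{equation}
In particular, if their projections meet, then the curves themselves meet, and
by~(H2) they coincide near that point.

\emph{Step 2: Graphs of uniform size.}
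After two replacements we have open discs~$\Sigma^-$ and~$\Sigma^+$ transverse
to~$X$ which lie in the projections of such curves. For $q\in M$, choose an
orbit segment through~$q$ whose interior crosses both discs before and
after~$q$, and take a spindle~$G$ around it. In its coordinates there are an
open disc~$D$ centered at $w=0$, an open interval $I\ni z(q)$, and smooth
functions $g_0^\pm<\inf I$ and $g_1^\pm>\sup I$ on~$D$ whose graphs lie in
$\Sigma^\pm\cap\inte G$. Cover~$M$ by finitely many sets
$V_i=\frac12D_i\times I_i$ of this kind, with spindles~$G_i$. Perform the
replacements in the~$G_i$ cyclically and indefinitely. From now on, $P^\pm$
denotes the union over all stages.

Let $p\in P^-\cap V_i$, and let~$C$ be a curve over~$p$ obtained from a
replacement in~$G_i$. Its projection misses the graphs of~$g_0^+$ and~$g_1^+$.
Otherwise Step~1 and the closedness of~$C$ would show that it contains one of
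these graphs, and~$w$ would take the value~$w(p)$ twice on~$C$. So the
component~$C_0$ of $C\cap\{w\in D_i\}$ over~$p$ stays between the two graphs.

Let $\eta(w)$ and $b(s)$ be cutoff functions with compact support in~$D_i$
and~$\RR$. The form $\eta^2z\,b(s)\,ds$ has compact support on~$C_0$, and
$ds\wedge dz=|\nabla s|^2+O(|\nabla s||\nabla w|)$. Stokes' theorem and
absorption give
\[
  \int_{C_0}\eta^2b\,|\nabla s|^2\le C_\eta\int_{C_0}|\nabla w|^2<\infty ,
\]
with a constant independent of~$b$. Thus~$C_0$ has finite area over compact
subsets of~$D_i$. By~(H1), $w\colon C_0\to D_i$ is proper, and hence a
diffeomorphism.

Write $C_0=\{(\sigma(w),w,f(w))\mid w\in D_i\}$. Holomorphicity means that
$d\sigma=(df+a(w,f)\cdot dw)\circ j(w,f)$. The closedness of the right-hand
side is a uniformly elliptic equation
\[
  \operatorname{div}\bigl(A(w,f)\operatorname{grad}f+B(w,f)\bigr)=0
\]
with smooth coefficients. Since the functions~$f$ are uniformly bounded, the
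De~Giorgi--Nash and Schauder estimates~\cite{GT} show that they form a
precompact set in $C^\infty_{\mathrm{loc}}(D_i)$. Let~$\cF_i^-$ be its closure,
and define~$\cF_i^+$ symmetrically. We call the graphs of their members
\emph{minus} and \emph{plus plaques}. Each plaque lifts to a curve, uniquely
up to translation.

Let~$A^\pm$ be the closure of~$P^\pm$. It contains all plaques of its sign,
and those from~$\cF_i^\pm$ cover $A^\pm\cap V_i$. Moreover, \emph{a minus
plaque and a plus plaque coincide near any common point}. If not, suitable
lifts would have an isolated intersection. Approximating curves would then
meet for an open interval of relative translations, contrary
to~\eqref{eq:nocross}.

\emph{Step 3: The case $A^-\cap A^+=\varnothing$.}
Here we convert the cyclic order in which orbits visit the two sets into an
angular function, much as in the proof of the main theorem of~\cite{MSTW}, and
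then average it following Fuller~\cite{Fu}. To each point outside
$A^-\cup A^+$ assign the pair of signs which records the last of the two sets
visited by its orbit and the next one. These visits exist because
$\Sigma^\pm\subset A^\pm$. The pair is locally constant, since the sets are
closed and disjoint and each of their points lies on a transverse plaque.

Choose a smooth $h\colon M\to[0,\frac12]$ which equals~$0$ near~$A^-$
and~$\frac12$ near~$A^+$. Define $g\colon M\to\RR/\ZZ$ by
\[
  g=\begin{cases}
    h&\text{at points of type }(-,+),\\
    -h&\text{at points of type }(+,-),\\
    0&\text{on $A^-$ and at points of type }(-,-),\\
    \frac12&\text{on $A^+$ and at points of type }(+,+).
  \end{cases}
\]
The plaques show that type $(+,+)$ does not occur near~$A^-$, nor type $(-,-)$
near~$A^+$. Hence~$g$ is smooth. Along an orbit, a lift of~$g$ gains~$\frac12$
during each passage from one set to the other, and it is constant at all other
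times. The return times to~$\Sigma^\pm$ are bounded, so for large~$T$ the gain
over every segment of duration~$T$ is positive. The closed one-form
$\int_0^T\Phi_t^*dg\,dt$ is then positive on~$X$, and it defines the required
foliation.

\emph{Step 4: The case $\Lambda=A^-\cap A^+\ne\varnothing$.}
Through a point of $\Lambda\cap V_i$ there pass plaques from~$\cF_i^-$
and~$\cF_i^+$. The set on which they agree is open and closed, so they are
equal. Hence $\Lambda\cap V_i$ is covered by the graphs of the compact family
$\cF_i^-\cap\cF_i^+$. These graphs lie in~$\Lambda$ and are pairwise disjoint,
and graphs for different~$i$ agree near common points. So~$\Lambda$ is a
lamination transverse to~$X$ whose plaques vary continuously in~$C^\infty$.

By minimality, orbits meet $M\setminus\Lambda$ in intervals of bounded
duration. Near the axis of a long thin flow box, $\Lambda$ is a closed family
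of disjoint graphs. Fill each gap between consecutive graphs $f_0<f_1$ with
the graphs of $(1-t)f_0+tf_1$, $0<t<1$. This does not depend on the flow box,
since it divides every orbit interval in a fixed ratio of time. If the heights
of a sequence of gaps tend to zero, then by compactness and disjointness
$f_1-f_0$ tends to zero with all derivatives. The enlarged family of graphs
therefore still varies continuously in~$C^\infty$, and it is the required
foliation.
\end{proof}

\begin{thm}[Existence of a transverse contact structure]
\label{thm:existence}
Every vector field on~$M$ with minimal flow is transverse to a contact
structure.
\end{thm}

\begin{proof}
If there is a $J$-positive or $J$-negative function~$\phi$ on~$M$,
take~$\xi_\phi$. Otherwise Proposition~\ref{prop:barrier} and its counterpart
provide the hypotheses of Proposition~\ref{prop:foliation}, and we obtain a
foliation transverse to~$X$. No leaf is a sphere, because the return map to
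such a leaf would preserve orientation and so have a fixed point. By Kazez and
Roberts~\cite{KR}, see also Bowden~\cite{Bo}, a cooriented foliation of~$M$
with continuous tangent plane field is a uniform limit of contact structures,
unless it is a foliation of $S^1\times S^2$ by spheres. Any sufficiently close
approximation is transverse to~$X$.
\end{proof}

\section{Tightness via invariant measures}
\label{sec:tight}

Suppose now that the flow of~$X$ is minimal and transverse to an overtwisted
contact structure~$\xi$. Orient~$M$ so that~$\xi$ is positive. Fix an
overtwisted disc~$\cD$ in standard form. Thus its characteristic foliation has
one singular point, which is elliptic, its boundary is a closed leaf, and all
other leaves run from the singular point towards the boundary. We will
approximate~$X$ by volume-preserving fields, construct a family of disjoint
holomorphic discs for each approximation, and show that two of the discs must
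meet.

\subsection{Approximations with a common chart}

Let~$\mu$ be an invariant probability measure. By minimality it is positive on
nonempty open sets.

\begin{lem}[Volume-preserving approximations]
\label{lem:approx}
There are vector fields $X_n\to X$, converging uniformly, and volume forms
$\mu_n\to\mu$, converging weakly, such that $\omega_n=i_{X_n}\mu_n$ is closed.
Moreover, there are a constant~$E$ and overtwisted discs~$\cD_n$ for~$\xi$, in
standard form, with $\int_{\cD_n}|\omega_n|\le E$.
\end{lem}

\begin{proof}
Choose finitely many contact vector fields which span~$TM$. Composing their
flows gives contactomorphisms~$g_y$, for~$y$ in a small closed ball
$B\subset\RR^d$, such that $y\mapsto g_y(p)$ is a submersion for every~$p$.
Average the measures $(g_y)_*\mu$ and the closed currents $(g_y)_*(X\mu)$
against smooth probability densities on~$B$ which are positive at~$0$ and
whose supports shrink to~$0$. By the submersion property both averages are
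smooth. The first is a positive density~$\mu_n$, because~$\mu$ has full
support. The second is a closed current $X_n\mu_n$, where $X_n(p)$ is a
weighted mean of the vectors $((g_y)_*X)(p)$. This proves the first assertion.
The submersion property also gives
\[
  \int_B\int_{g_y(\cD)}|\omega_n|\,dy\le C\mu_n(M)=C,
\]
so we can take $\cD_n=g_{y_n}(\cD)$ for a suitable~$y_n$.
\end{proof}

The densities~$\mu_n$ need not have a common positive lower bound. We correct
this in one flow box by changing coordinates. Write $Q_r=[-r,r]^3$ and
$S=[-4,4]^2$. After multiplying~$X$ by a constant, we may assume that some flow
box contains~$Q_5$. We identify~$S$ with the transverse square
$S\times\{0\}$ in it.

\begin{lem}[Charts with a lower bound for the flux]
\label{lem:chart}
After passing to a subsequence, there are orientation preserving smooth
embeddings $F_n\colon Q_4\to M$ with $(F_n)_*\partial_z=X_n$ and
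\[
  F_n^*\omega_n=\rho_n(w)\,dw_1\wedge dw_2,\qquad \rho_n\ge c_0>0.
\]
They map $S\times\{0\}$ onto~$S$, and they converge uniformly to a topological
embedding~$F$ with $\partial_zF=X\circ F$.
\end{lem}

\begin{proof}
Over $\inte S$ we can write $\mu=\mu_S\times dz$. The measure~$\mu_S$ is
positive on nonempty open sets. It has no atoms, since~$\mu$ is finite and
there are no periodic orbits. By the theorem of Oxtoby and Ulam~\cite{OU},
there is a homeomorphism~$h$ of~$S$, fixing the boundary, which carries~$\mu_S$
to~$m$ times Lebesgue measure for some $m>0$.

For large~$n$, the flow~$\Phi^n$ of~$X_n$ embeds $S\times[-4,4]$ in~$M$. These
embeddings converge uniformly to the one given by~$\Phi$, and in them
$\mu_n=\omega_n|_S\times dz$. Weak convergence therefore implies
$\liminf\int_U\omega_n\ge\mu_S(U)$ for open $U\subset\inte S$.

Divide~$S$ into~$k^2$ equal squares~$R$. Approximate~$h$ within~$1/k$ by a
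diffeomorphism~$g$, so closely that for large~$n$ the smooth positive density
$\nu=g_*(\omega_n|_S)$ gives each~$R$ a mass greater than $m|R|/2$. Next
compose~$g$ with a product map $(w_1,w_2)\mapsto(\ell(w_1),\ell(w_2))$,
where~$\ell$ fixes the division points, has very small derivative at them, and
satisfies $0<\ell'\le2$. This preserves each square and makes $\nu>m$ near the
grid lines. There is then a smooth density $\nu'\ge m/4$ which agrees
with~$\nu$ near the grid and has the same mass in every square. By Moser's
theorem, a diffeomorphism preserving each square carries~$\nu$ to~$\nu'$.

The total composition~$h_n$ is within $O(1/k)$ of~$h$. Let~$k$ and~$n$ tend to
infinity, and set $F_n(w,z)=\Phi^n_z(h_n^{-1}(w))$ and $c_0=m/4$.
\end{proof}

By minimality, the failure of a transverse one-form to be closed can be
confined to this chart.

\begin{lem}[Forms which are closed outside the chart]
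\label{lem:forms}
There is a compact set $K\subset\inte Q_2$ such that for large~$n$ there is a
one-form~$\alpha_n$ on~$M$ with $\alpha_n(X_n)>0$, which is closed outside
$F_n(K)$ and for which $F_n^*\alpha_n|_{Q_2}$ is independent of~$n$.
\end{lem}

\begin{proof}
Let $b\ge0$ be a nonzero smooth function supported in $F(\inte Q_1)$, and put
$f=\int_0^T(1-t/T)\,b\circ\Phi_t\,dt$. Then
$Xf=\frac1T\int_0^Tb\circ\Phi_t\,dt-b$. For large~$T$ this has a positive lower
bound outside $\supp b$. For large~$n$ we have $\supp b\subset F_n(\inte Q_1)$,
and hence $X_nf\ge c>0$ outside $F_n(\inte Q_1)$.

The functions $f\circ F_n$ and their $z$-derivatives converge uniformly to
$f\circ F$ and its $z$-derivative. Mollifying $f\circ F$ therefore gives a
smooth function~$\hat f$ on~$Q_3$ such that, for all large~$n$, both
$\hat f-f\circ F_n$ and its $z$-derivative are smaller in absolute value than
a prescribed $\epsilon>0$.

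For $i=1,2$, let~$\eta_i$ be a cutoff function equal to one on~$Q_i$ and
supported in $\inte Q_{i+1}$. Using the chart~$F_n$, define
\[
  f_n=f+\eta_2(\hat f-f),\qquad
  \alpha_n=(1-\eta_1)\,df_n+\eta_1\,dz .
\]
If~$\epsilon$ is small, then $X_nf_n>0$ outside $F_n(\inte Q_1)$. Since
$f_n=\hat f$ on~$Q_2$, all assertions hold with $K=\supp\eta_1$.
\end{proof}

\subsection{The family of holomorphic discs}

For large~$n$ the field $X_n'=X_n/\alpha_n(X_n)$ is transverse to~$\xi$.
Let~$\lambda_n$ be the contact form for~$\xi$ with $\lambda_n(X_n')=1$. Choose
a complex structure on the oriented bundle $TM/\RR X_n$ which is the standard
one of the $w$-plane over $F_n(Q_2)$. Let~$J_n$ be the structure adapted
to~$X_n'$ whose one-form is~$\lambda_n$ for $s\ge-1$, is~$\alpha_n$ for
$s\le-2$, and is a convex combination in between. In the chart~$F_n$, the
restriction of~$J_n$ to $(-\infty,-2]\times Q_2$ does not depend on~$n$. For
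every $J_n$-curve, $u^*\omega_n$ is comparable to $|\nabla^\perp u|^2$, with
constants that may depend on~$n$.

\begin{prop}[Discs of every depth]
\label{prop:bishop}
For each large~$n$ there is a family of pairwise disjoint $J_n$-holomorphic
discs~$u_\tau$ in $(-\infty,0]\times M$, with boundary in $\{s=0\}$, such that
$\int u_\tau^*\omega_n\le E$ and such that $m(\tau)=\min s\circ u_\tau$ takes
every negative value.
\end{prop}

\begin{proof}
The boundary $\{s=0\}$ is strictly pseudoconvex, with complex
tangencies~$\xi$. If~$\alpha_s$ is the family of forms defining~$J_n$, then
by~\eqref{eq:cr} the closed form $\omega_n+\epsilon\,d(e^s\alpha_s)$
tames~$J_n$ on $\{s\le0\}$ for small $\epsilon>0$.

We can therefore apply the Gromov--Eliashberg construction for the overtwisted
disc $\{0\}\times\cD_n$, see~\cite{El90,Ho}. No integrability is needed at the
elliptic point~\cite{Ye,GS}. The construction yields a maximal continuous
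family of pairwise disjoint embedded discs~$u_\tau$ issuing from that point,
with two properties. First, the boundary of~$u_\tau$ is a simple closed curve
in~$\cD_n$, and~$u_\tau$ is homotopic relative to its boundary to the subdisc
which this curve bounds. Second, if the family stays in a compact set, then a
sequence of its members converges to a connected nodal curve which consists of
a nonconstant disc with boundary in~$\cD_n$ and of spheres, at least one of
them nonconstant.

The first property gives the bound by~$E$. The conclusion of the second is
impossible here. Some nonconstant sphere would meet the disc, so their
intersection number would be positive. But the sphere lies in $\{s<0\}$ by
pseudoconvexity, and translating it downwards separates it from the disc
without crossing the boundary. Thus the continuous function~$m$ is unbounded
below, and it tends to zero at the start of the family.
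\end{proof}

The lowest part of each deep disc contains a transverse piece whose size does
not depend on~$n$. This is the purpose of the common chart.

\begin{lem}[Transverse pieces of uniform size]
\label{lem:cap}
There is a $\delta>0$, independent of~$n$ and~$\tau$, with the following
property. If $m(\tau)\le-4$, then $u_\tau-m(\tau)$ contains, in the
chart~$F_n$, a graph
\[
  \{(\sigma(w),w,f(w))\mid w\in D\}\subset[0,1]\times Q_2
\]
over an open disc~$D$ of radius~$\delta$, where~$\sigma$ and~$f$ have Lipschitz
constant at most~$1/\delta$.
\end{lem}

\begin{proof}
By~\eqref{eq:laplace}, the function~$s$ is harmonic near each of its minimum
points on~$u_\tau$ which does not lie over $F_n(K)$. The set of minimum points
is not open, so one of them lies over $F_n(K)$.

If the lemma fails, take a counterexample for each $\delta=1/k$, translated so
that its minimum is zero. The parts of these discs in
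$(-2,2)\times\inte Q_2$ are holomorphic for one fixed structure. On them,
Lemma~\ref{lem:chart} gives $\int dw_1\wedge dw_2\le E/c_0$. By
Lemma~\ref{lem:area} and~(H3), a subsequence converges in
$(-1,1)\times\inte Q_2$ to a curve which lies in $\{s\ge0\}$ and meets
$\{0\}\times K$. A branch through such a point cannot lie in a vertical plane,
by the open mapping theorem. So the limit has a point, other than a node, at
which~$w$ is a local diffeomorphism. Near this point the convergence is
smooth. Hence the discs of the subsequence eventually contain graphs of a
fixed radius and a fixed Lipschitz constant, a contradiction.
\end{proof}

\begin{lem}[Vertical limits]
\label{lem:vertical}
Fix~$n$. There are parameters~$\tau_k$, levels $a_k\le-4$, and holomorphic
maps~$\iota_k$ from discs exhausting~$\CC$ to the unit disc, such that
$u_{\tau_k}\circ\iota_k-a_k$ converges in $C^\infty_{\mathrm{loc}}$ to an
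affine parametrization of a vertical plane of~$X_n'$.
\end{lem}

\begin{proof}
Constants may now depend on~$n$. Let~$L$ be large, put $\epsilon=L^{-3}$, and
consider a very deep disc $u=u_\tau$. Fix a minimum point of~$s$. For a regular
value $c\in(m(\tau),0)$, let~$B_c$ be the component of $\{s\le c\}$ containing
this point, with its holes filled in. The~$B_c$ are nested closed discs, and
$s=c$ on~$\partial B_c$. If~$u$ is deep enough, there are more than
$E/\epsilon$ disjoint annuli between such discs, with levels $c<c'\le-6$
and $L\le c'-c\le L+1$. One of them, say~$A$, satisfies
$\int_Au^*\omega_n\le\epsilon$.

For large~$L$ we have $c-2\le s\le c'+2$ on~$A$. Otherwise we could apply
Lemma~\ref{lem:area} at an extremum of $s|_A$, with $K=U=M$ and $N=1$, and
obtain an area bound $C\epsilon$ which contradicts~(H1). Applying~(H1) at a
point of the middle level also shows that
\[
  I=\int_A|\nabla s|^2\ge c_1>0 .
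\]

Identify~$A$ conformally with $[0,L']\times\RR/\ell\ZZ$, where $L'=c'-c$, in
such a way that $v=s-c-t_1$ vanishes on~$\partial A$. Then $|v|\le L+3$,
and~\eqref{eq:laplace} gives, for large~$L$,
\[
  \int_A|\nabla v|^2=-\int_Av\,\Delta s
  \le CL\bigl(\sqrt{\epsilon I}+\epsilon\bigr)\le\frac I{100}.
\]
Since $I=L'\ell+\int_A|\nabla v|^2$, it follows that
$\int_A|\nabla v|^2\le L'\ell/99$ and $\ell\ge c_2/L$. In particular, at some
point of the middle third of~$A$ we have $|\nabla v|<\frac12$, and hence
$|\nabla s|>\frac12$.

Lift~$u$ to the strip covering~$A$, and restrict it to the disc of radius~$L/3$
around this point. This disc covers~$A$ at most $CL^2$ times, so the integral
of~$\omega_n$ over it is at most $C/L$. Choose a point at which the product of
$|\nabla u|$ and the distance to the boundary of the disc is largest. Rescaling
about this point gives a map on a disc of radius at least $c_3L$ whose gradient
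has norm one at the origin and norm at most two everywhere.

Let $L\to\infty$, and translate the maps by the levels~$a_k$ of their centers.
By elliptic regularity, a subsequence converges to a nonconstant holomorphic
map on~$\CC$ with bounded gradient and $\nabla^\perp u=0$. It factors through
the parametrization of a vertical plane by an entire function with bounded
derivative, and such a function is affine.
\end{proof}

\subsection{Two discs must meet}

It remains to choose~$n$ and to combine the last two lemmas.

\begin{thm}[Tightness of transverse contact structures]
\label{thm:tight}
Every contact structure transverse to a minimal flow on~$M$ is universally
tight.
\end{thm}

\begin{proof}
Suppose first that~$\xi$ itself is overtwisted, and let~$\delta$ be given by
Lemma~\ref{lem:cap}. Choose finitely many open discs $d_i\subset S$ such that
every disc of radius~$\delta$ in~$S$ contains one of them. In each
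$F(d_i\times\{0\})$ choose a relatively compact open disc. Every $X$-orbit
crosses all of these smaller discs within a bounded time. By transversality
and compactness, so does every $X_n$-orbit for large~$n$. For large~$n$ the
smaller discs also lie in $F_n(d_i\times\{0\})$. Fix such an~$n$. Then for
every disc $D\subset S$ of radius~$\delta$, each $X_n$-orbit contains a segment
$F_n(\{w_0\}\times[-4,4])$ with $w_0\in D$.

Take~$\tau_k$ and~$a_k$ from Lemma~\ref{lem:vertical}, and choose~$\tau_k'$
with $m(\tau_k')=a_k$. Since a vertical plane is unbounded below, we have
$m(\tau_k)<a_k$, and hence $\tau_k'\ne\tau_k$, for large~$k$. By
Lemma~\ref{lem:cap}, the disc $u_{\tau_k'}-a_k$ contains the graph of a map
$(\sigma_k,f_k)$. A subsequence of these maps converges locally uniformly, on
an open disc~$D$ of radius~$\delta$, to a map $(\sigma,f)$.

The limiting vertical plane contains $\RR\times\{w_0\}\times[-4,4]$ for some
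$w_0\in D$. So it passes through $(\sigma(w_0),w_0,f(w_0))$ at some parameter
$\zeta_0\in\CC$. Near~$\zeta_0$, write
$u_{\tau_k}\circ\iota_k-a_k=(s_k,w_k,z_k)$ in the chart~$F_n$. The planar maps
\[
  \zeta\mapsto\bigl(s_k(\zeta)-\sigma_k(w_k(\zeta)),\;
  z_k(\zeta)-f_k(w_k(\zeta))\bigr)
\]
converge uniformly near~$\zeta_0$ to a local diffeomorphism which vanishes
at~$\zeta_0$. By degree theory they have zeros for large~$k$. Thus
$u_{\tau_k}$ meets $u_{\tau_k'}$, contrary to Proposition~\ref{prop:bishop}.
Hence~$\xi$ is tight.

The lift of a minimal flow to a connected finite cover is minimal. Indeed, the
number of points which a minimal set has in a fiber is an invariant upper
semicontinuous function on~$M$. It is therefore constant, which forces the
minimal set to be open. Thus~$\xi$ is tight in every finite cover. Finally,
$\pi_1(M)$ is residually finite by Hempel's theorem~\cite{He} and
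geometrization. An overtwisted disc in the universal cover would therefore
embed in some finite cover, so there is none.
\end{proof}

\end{document}
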